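\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\dr}{dr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\dist}{dist}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\JS}{\mathcal{Z}}

\title[On the decomposition rank of group $C^*$-algebras]{On the decomposition rank of $C^*$-algebras of finitely generated amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Eckhardt and Wu conjectured that the $C^*$-algebra of a finitely generated elementary amenable group has finite decomposition rank only if the group has polynomial growth. We disprove this conjecture. In fact, every countable amenable group $H$ embeds in a finitely generated amenable group $G$ such that $C^*(G)$ has decomposition rank one, and $G$ is elementary amenable if $H$ is. It follows that, for finitely generated elementary amenable groups, finite nuclear dimension does not force finite Hirsch length either. We also give a counterexample of Hirsch length one, namely a finitely generated semidirect product of Hall's universal locally finite group and $\Z$. The starting point is an ideal intersection argument for commutative subalgebras generated by conjugates of an involution.
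\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a countable discrete amenable group and let $C^*(G)$ be its group $C^*$-algebra. We write $\dr$ for the decomposition rank of Kirchberg and Winter~\cite{KW} and $\dn$ for the nuclear dimension of Winter and Zacharias~\cite{WZ}. Both extend covering dimension to nuclear $C^*$-algebras, and $\dn \leq \dr$. For $G = \Z^d$ both take the value $d$ on $C^*(G)$, and it is a basic problem to find out what they measure for other groups \cite[Problem LXXXIV]{STW}. Our point of departure is the following theorem of Eckhardt, Gillaspy and McKenney.

\begin{thm}[\cite{EGM}]\label{egm}
If $G$ is a finitely generated virtually nilpotent group, then $C^*(G)$ has finite decomposition rank.
\end{thm}

By Gromov's theorem, these are exactly the finitely generated groups of polynomial growth. Recall that the elementary amenable groups form the smallest class that contains the finite and the abelian groups and is closed under subgroups, quotients, extensions and directed unions. Eckhardt and Wu \cite[Conjecture II]{EW} conjectured that the converse of Theorem~\ref{egm} holds in this class: \emph{a finitely generated elementary amenable group $G$ satisfies $\dr C^*(G) < \infty$ if and only if it has polynomial growth}. This is Problem LXXXVI in the list of Schafhauser, Tikuisis and White~\cite{STW}. They note that no finitely generated group without polynomial growth, elementary amenable or not, was known to have a $C^*$-algebra of finite decomposition rank.

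The standard obstruction to finite decomposition rank is the failure of strong quasidiagonality. Carri\'on, Dadarlat and Eckhardt~\cite{CDE} found this obstruction in many wreath products, including the lamplighter group. Eckhardt~\cite{E} showed that it is absent from certain polycyclic groups of exponential growth. For nuclear dimension, Eckhardt and Wu~\cite{EW} proved finiteness for all virtually polycyclic groups, and they made a companion conjecture that links finite nuclear dimension to finite Hirsch length.

In this paper we answer Problem LXXXVI in the negative. Our main result, Theorem~\ref{main}, says that \emph{every countable amenable group $H$ embeds in a finitely generated amenable group $G$ with $\dr C^*(G) = \dn C^*(G) = 1$, and $G$ is elementary amenable if $H$ is}. So no amenable subgroup is an obstruction to finite decomposition rank. In particular there are continuum many counterexamples of exponential growth and infinite Hirsch length (Corollary~\ref{many}). The conjecture cannot be repaired by assuming finite Hirsch length, because Theorem~\ref{hall} gives \emph{a finitely generated (locally finite)-by-$\Z$ group of exponential growth whose $C^*$-algebra has decomposition rank one}. The value one is optimal. Indeed, decomposition rank zero implies real rank zero, which Scarparo has excluded for infinite finitely generated elementary amenable groups \cite[Theorem 2.3]{Sc}. Our groups are not virtually solvable, and we do not decide the conjecture for virtually solvable groups.

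The method starts from an idea of Svensson and Tomiyama~\cite{ST}. They showed that a certain commutative subalgebra of $C(X) \rtimes \Z$ meets every non-zero ideal, by finding enough characters of it that have only one state extension. We use a finite form of this argument. In a group $W$ with many wreath product subgroups, a configuration with exactly one lit lamp plays the role of an aperiodic point: all of its state extensions agree on a prescribed finite subset of $W$ (Proposition~\ref{lamp}). This places a projection of known shape in every non-zero ideal, and below every non-zero positive element. We deduce that the augmentation ideal of $C^*(W)$ is simple and absorbs the Jiang--Su algebra $\JS$ (Corollary~\ref{simple} and Proposition~\ref{zstable}). Simplicity of augmentation ideals in group rings, for Hall's universal group among others, goes back to~\cite{BHPS}. In Section~\ref{secdr} we pass to $C^*(W \rtimes \Z)$, which is an extension of $C(\T)$ by a simple algebra. Finite decomposition rank does not pass to extensions in general, and we deal with this by constructing quasicentral projections (Proposition~\ref{qc}). Sections~\ref{secfg} and~\ref{sechall} show how to make $W \rtimes \Z$ finitely generated.

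\section{Notation and preliminaries}
All groups are discrete, $[a,b] = aba^{-1}b^{-1}$, and $M \wr K = (\bigoplus_K M) \rtimes K$ is the restricted regular wreath product. We identify $M$ with the summand at $1 \in K$. For an amenable group $W$ we let $\tau$ be the canonical tracial state of $C^*(W)$, which is faithful. The augmentation ideal $I(W)$ is the kernel of the trivial representation. It is the closed span of the elements $1-g$ with $g \in W$. For a finite subgroup $L$ we put $e_L = |L|^{-1}\sum_{g \in L} g$.

Ideals are closed and two-sided. A \emph{trace} is a densely finite lower semicontinuous tracial weight, and $\precsim$ denotes Cuntz subequivalence. For a unital $C^*$-algebra $B$, we write $\GL_0(B)$ for the identity component of its group of invertible elements.

Let $A_\infty = \bigcup_n A_n$ be the finitary alternating group, and fix the involution $x = (1\,2)(3\,4)$. For $n \geq 5$, let $d_n$ be the least dimension of a non-trivial irreducible representation of $A_n$.

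\begin{lem}\label{alt}
We have $d_n \to \infty$. In any $d$-dimensional representation of $A_n$, $n \geq 5$, the fixed space of $x$ has dimension at least $d/3$.
\end{lem}
\begin{proof}
A non-trivial representation of $A_n$ is faithful on a copy of $(\Z/2)^{\lfloor n/4 \rfloor}$, so $d_n \geq \lfloor n/4 \rfloor$. The three involutions of the Klein four-group in $A_4$ are conjugate to $x$, and each character of that group is trivial on at least one of them. This gives the second claim.
\end{proof}

We shall work with the following class of groups.

\begin{defn}\label{disp}
A countable group $W$ is \emph{displacing} if
\begin{enumerate}
\item $W$ is perfect and contains a copy of $A_\infty$, which we fix;
\item for every finitely generated subgroup $K \leq W$ there is $s \in W$ such that $g(sKs^{-1})g^{-1}$ commutes with $h(sKs^{-1})h^{-1}$ for all distinct $g,h \in K$.
\end{enumerate}
We then say that $s$ \emph{displaces} $K$.
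\end{defn}

The next lemma uses standard commutator identities, compare~\cite{BIP}.

\begin{lem}\label{eight}
Every element of a displacing group $W$ is a product of at most eight conjugates of $x$. In particular, $W$ has no proper subgroup of finite index.
\end{lem}
\begin{proof}
Let $u,v \in W$, let $s$ displace $K = \langle x,u,v \rangle$, and put $u' = sus^{-1}$ and $v' = svs^{-1}$. Since $xu'x^{-1}$ commutes with $v'$, we have $[u',v'] = [[u',x],v']$. So every commutator is a product of four conjugates of $x$.

Now write an arbitrary element as a product $h = c_1 \cdots c_m$ of commutators. Choose a finitely generated subgroup $K$ that contains their entries and an element $g$ of order greater than $m$, and let $s$ displace $K$. After conjugating $h$ by $s$, we may assume that the entries lie in $M = sKs^{-1}$. The groups $g^jMg^{-j}$, $0 \leq j \leq m$, commute pairwise. Hence $c = \prod_{j=1}^m g^jc_jg^{-j}$ is a single commutator, and
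\[
y = \prod_{j=0}^{m-1} g^j(c_{j+1} \cdots c_m)g^{-j}
\]
satisfies $[y,g] = hc^{-1}$. Thus $h$ is a product of two commutators.

Finally, a normal subgroup of finite index contains the infinite simple group $A_\infty$. It therefore contains $x$, and so equals $W$.
\end{proof}

We now collect the results that we quote. Decomposition rank does not increase on passing to quotients or hereditary subalgebras. It is invariant under stable isomorphism, and on a finite direct sum it is the maximum over the summands~\cite{KW}. If every finite subset of $A$ can be approximated from subalgebras of decomposition rank at most $n$, then $\dr A \leq n$; this follows from the definition and Arveson's extension theorem. A non-zero hereditary subalgebra of a separable simple $C^*$-algebra is stably isomorphic to it, and the inclusion is an isomorphism on $K$-theory~\cite{Br}. For separable algebras, real rank zero, stable rank one and $\JS$-stability are invariant under stable isomorphism~\cite{BP,Ri1,TW}. In a unital algebra of stable rank one, every $K_1$-class is represented by a unitary of the algebra, and a unitary of trivial class lies in the identity component~\cite{Ri2}.

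\begin{thm}[Hirshberg--Orovitz {\cite[Theorem 4.1]{HO}}]\label{ho}
Let $B \neq \C$ be a simple, separable, unital, nuclear $C^*$-algebra. Suppose that for every finite set $\mathcal{F} \subseteq B$, every $\varepsilon > 0$, every non-zero $a \in B_+$ and every $k \geq 1$ there is a completely positive contractive order zero map $\psi \colon M_k \to B$ such that $1 - \psi(1) \precsim a$ and $\|\psi(y)b - b\psi(y)\| < \varepsilon$ for all $b \in \mathcal{F}$ and all contractions $y \in M_k$. Then $B$ is $\JS$-stable.
\end{thm}

\begin{thm}[Szab\'o \cite{Sz}]\label{szabo}
Let $I$ be a simple, separable, nuclear, stably finite, $\JS$-stable $C^*$-algebra with finitely many rays of extremal traces. Then every action $\alpha$ of a countable amenable group on $I$ is cocycle conjugate to $\alpha \otimes \mathrm{id}_{\JS}$. In particular, the crossed product is $\JS$-stable.
\end{thm}

\begin{thm}\label{reg}
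Let $D$ be a simple, separable, unital, nuclear, $\JS$-stable $C^*$-algebra that satisfies the UCT and has a unique tracial state. Suppose that $D$ has non-zero projections of arbitrarily small trace. Then $D$ has stable rank one and real rank zero, and $\dr D \leq 1$.
\end{thm}

The first two conclusions are due to R{\o}rdam \cite[Sections 6 and 7]{Ro}. The last is \cite[Theorem B]{CETWW}, which applies because the trace is quasidiagonal by \cite[Theorem A]{TWW}.

\begin{thm}[Kachkovskiy--Safarov {\cite[Theorem 1.1]{KS}}]\label{ks}
There is a constant $C$ with the following property. If $B$ is a unital $C^*$-algebra of real rank zero and $z \in B$, then the distance from $z$ to the normal elements of finite spectrum is at most
\[
C\Bigl(\|zz^* - z^*z\|^{1/2} + \sup_{\lambda \in \C} \dist\bigl(z - \lambda, \GL_0(B)\bigr)\Bigr).
\]
\end{thm}

\section{The structure of $I(W)$}
In this section and the next, $W$ is an amenable displacing group, $I = I(W)$, and $q$ is the projection $(1-x)/2 \in I$.

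Let $K \leq W$ be a finitely generated subgroup containing $A_5$, let $s$ displace $K$, and let $F \subseteq K \setminus \{1\}$ be finite. The involutions $y_g = gsxs^{-1}g^{-1}$, $g \in K$, commute. We think of them as lamps, and consider the projection
\begin{equation}\label{edef}
e = \frac{1-y_1}{2}\prod_{g \in F}\frac{1+y_g}{2} \in I,
\end{equation}
on which the lamp at $1$ is lit and the lamps in $F$ are not. By part (1) below, every state that takes the value $1$ on $e$ agrees with $\tau$ on $F$. This is the unique extension property that we need.

\begin{pro}\label{lamp}
The projections \eqref{edef} have the following properties.
\begin{enumerate}
\item $ege = 0$ for all $g \in F$.
\item The ideal of $C^*(W)$ generated by $e$ is $I$.
\item For every non-zero $a \in C^*(W)_+$ there is a finite set $F \subseteq W \setminus \{1\}$ such that $e \precsim a$ for every choice of $K$ and $s$ as above.
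\end{enumerate}
\end{pro}
\begin{proof}
For $g \in F$ we have $ege = ey_gge = egy_1e = -ege$, which proves (1).

For (2), let $\pi$ be a non-trivial unitary representation of $W$. We must show that $\pi(e) \neq 0$. By Lemma~\ref{eight}, $\pi(y_1) \neq 1$. The groups $gsA_5s^{-1}g^{-1}$, $g \in F \cup \{1\}$, commute pairwise, so $\pi$ gives a representation of a direct product of copies of $A_5$. It has an irreducible subrepresentation $\bigotimes_g \rho_g$ with $\rho_1(x) \neq 1$. Then $\rho_1(x)$ has the eigenvalue $-1$, and every $\rho_g(x)$ has the eigenvalue $1$ by Lemma~\ref{alt}. Hence $\pi(e) \neq 0$.

For (3), we may assume that $\tau(a) = 1$. Choose $b \in \C[W]$ with $\tau(b) = 1$ and $\|a-b\| < 1$, and let $F$ be the support of $b-1$. By (1) we have $ebe = e$, so $\|eae - e\| < 1$. Thus $eae$ is invertible in $eC^*(W)e$, and $e \precsim a$.
\end{proof}

Parts (2) and (3) immediately give the following.

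\begin{cor}\label{simple}
Every non-zero ideal of $C^*(W)$ contains $I$. In particular, $I$ is simple.
\end{cor}

The shape of $e$ also supplies the comparison required in Theorem~\ref{ho}.

\begin{pro}\label{zstable}
The algebra $I$ is $\JS$-stable.
\end{pro}
\begin{proof}
It suffices to apply Theorem~\ref{ho} to $B = qIq$. The algebra $I$ is infinite-dimensional and has a faithful bounded trace, so it is not an algebra of compact operators. Hence $B \neq \C$.

Let $\mathcal{F}$, $\varepsilon$, $a$ and $k$ be given. We may assume that $\mathcal{F} \subseteq q\C[W]q$. Choose $F$ for $a$ as in Proposition~\ref{lamp}(3), and choose $n \geq 5$ with $d_n \geq 3k$. Let $K$ be a finitely generated subgroup containing $A_n$ and $F$ such that $\mathcal{F} \subseteq \C[K]$, and let $s$ displace $K$.

The conjugates of $A_n$ by the elements $s^{-1}gs$, $g \in F$, commute with each other and with $K$. They define a homomorphism $\theta$ from the direct product $L = A_n^F$ to the centralizer of $K$. Let $f \in \C[L]$ be the tensor product of the projections $(1+x)/2$ in the factors. Then
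\[
q\theta(f) = s^{-1}es \precsim a .
\]
In the trivial representation of $L$ we have $f = 1$. In every other irreducible representation, $f$ has rank at least $k$ by Lemma~\ref{alt}. Represent $M_k$ with the largest possible multiplicity in each matrix block of $\C[L]$. This gives a $*$-homomorphism $\varphi \colon M_k \to \C[L]$, and comparing ranks shows that $1 - \varphi(1) \precsim f$ in $\C[L]$.

Since $q \in \C[K]$, the formula $\psi(y) = q\theta(\varphi(y))$ defines a $*$-homomorphism $M_k \to B$ whose range commutes with $\mathcal{F}$. Moreover $q - \psi(1) \precsim q\theta(f) \precsim a$. This subequivalence also holds in the hereditary subalgebra $B$.
\end{proof}

We next determine the traces. The use of central sequences to make an extremal character multiplicative is familiar from Thoma's work on the infinite symmetric group~\cite{Th}.

\begin{pro}\label{trace}
Every trace on $I$ is a scalar multiple of $\tau$.
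\end{pro}
\begin{proof}
We first show that a trace $\sigma$ on $I$ is bounded. Put $\|y\|_\sigma = \sigma(y^*y)^{1/2}$. As $q$ is a projection, $\sigma(q) < \infty$. Lemma~\ref{eight} and the identity $1-gh = (1-g) + g(1-h)$ give
\[
\|1-g\|_\sigma \leq R := 16\,\sigma(q)^{1/2} \qquad (g \in W).
\]
Let $m_j \in \C[W]$ be the averages over a left F{\o}lner sequence. Then $\|1-m_j\|_\sigma \leq R$, and $ym_j \to 0$ in norm for every $y \in I$. By lower semicontinuity,
\[
\|y\|_\sigma \leq \liminf_j \|y(1-m_j)\|_\sigma \leq R\|y\|.
\]
So $\sigma$ is bounded and extends to $C^*(W) = I + \C 1$. By the Krein--Milman theorem it remains to show that an extremal tracial state $\sigma$ of $C^*(W)$, other than the trivial character, equals $\tau$.

Fix $n \geq 5$ and $\delta > 0$. By Lemma~\ref{eight} we have $\sigma(x) \neq 1$, so $\sigma(e_{A_n}) < 1$. As in the previous proof, every finite subset of $W$ commutes with some conjugate of $A_n$. Choose conjugates $A^{(j)}$ of $A_n$ that commute with any given element of $W$ for large $j$. The GNS representation of $\sigma$ generates a factor, so $e_{A^{(j)}}$ converges weakly there to the scalar $\sigma(e_{A_n})$. For a finite subgroup $L$ we therefore get
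\[
\sigma(e_{LA^{(j)}}) = \sigma(e_Le_{A^{(j)}}) \longrightarrow \sigma(e_L)\sigma(e_{A_n}).
\]
By iterating, we find a product $L$ of finitely many commuting conjugates of $A_n$ with $\sigma(e_L) < \delta$. Its non-trivial irreducible representations have dimension at least $d_n$.

Let $g \neq 1$. After conjugating $L$ by an element that displaces $\langle g, L \rangle$, we may assume that $L$ commutes with $gLg^{-1}$. Let $e^\rho_{ij}$ be matrix units for $\C[L]$, and put $f^\rho_{ij} = ge^\rho_{ij}g^{-1}$. Consider the projection $p = \sum_{\rho \neq 1}\sum_i e^\rho_{ii}f^\rho_{ii}$. For fixed $\rho$ and $i$, the projections $e^\rho_{ii}f^\rho_{jj}$ are equivalent, orthogonal and dominated by $e^\rho_{ii}$. Hence $\sigma(p) \leq 1/d_n$. Also
\[
\sigma(g(1-e_L)) = \sum_{\rho \neq 1}\sum_i \sigma(e^\rho_{ii}\,g\,e^\rho_{ii}) = \sigma(pg).
\]
It follows that $|\sigma(g)| \leq \sigma(e_L) + \sigma(p) < \delta + 1/d_n$. Since $n$ and $\delta$ were arbitrary, $\sigma(g) = 0$.
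\end{proof}

\section{Decomposition rank of $C^*(W \rtimes \Z)$}\label{secdr}
Let $\alpha$ be an automorphism of $W$ such that $\alpha^k$ is not inner for any $k \neq 0$. Put $G = W \rtimes_\alpha \Z$ and $A = C^*(G)$, and let $t$ be the generator of $\Z$. With $J = I \rtimes_\alpha \Z$ we have an exact sequence
\[
0 \longrightarrow J \longrightarrow A \longrightarrow C(\T) \longrightarrow 0 .
\]
Since $W$ is infinite, $I$ acts non-degenerately on $\ell^2(W)$ and on $\ell^2(G)$. In particular $J$ is an essential ideal of $A$. We write $J^+ = J + \C 1$.

\begin{pro}\label{J}
The ideal $J$ is simple, has stable rank one and real rank zero, and satisfies $\dr J \leq 1$.
\end{pro}
\begin{proof}
For $k \neq 0$, let $W$ act on itself by $g \cdot w = gw\alpha^k(g)^{-1}$. There is no fixed point, because $\alpha^k$ is not inner. By Lemma~\ref{eight} there is then no finite orbit. So this action has no non-zero invariant vector in $\ell^2(W)$.

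Suppose that $\alpha^k = \Ad u$ on $I$ for a unitary multiplier $u$. Then $u$ lies in the group von Neumann algebra of $W$, and $u^*\delta_1$ is such an invariant vector, which is impossible. Hence $J$ is simple by Corollary~\ref{simple} and Kishimoto's theorem \cite[Theorem 3.1]{Ki}. It is $\JS$-stable by Propositions~\ref{zstable} and~\ref{trace} and Theorem~\ref{szabo}.

Let $\sigma$ be a trace on $J$. By Proposition~\ref{trace}, its restriction to $I$ is $c\tau$ for some $c \geq 0$. As $I$ contains an approximate unit for $J$, the trace $\sigma$ is bounded, of norm $c$. For $k \neq 0$ and $y \in I$, the Cauchy--Schwarz inequality gives $|\sigma(yt^k)| \leq c\|y\delta_1\|$. So there is a unique $\xi \in \ell^2(W)$ with $\sigma(yt^k) = \langle y\delta_1, \xi \rangle$ for all $y \in I$. The identity
\[
\sigma(gy\alpha^k(g)^{-1}t^k) = \sigma(gyt^kg^{-1}) = \sigma(yt^k)
\]
shows that $\xi$ is invariant, so $\xi = 0$. Thus $\sigma$ is $c$ times the canonical trace.

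Consequently the full corner $D = qJq$ is simple and $\JS$-stable and has a unique tracial state. It satisfies the UCT because $A$ does~\cite{Tu} and $C(\T)$ does. A minimal projection of $\C[A_n]$ below $q$ lies in $D$ and has canonical trace at most $|A_n|^{-1/2}$. So Theorem~\ref{reg} applies to $D$, and its conclusions pass to the stably isomorphic algebra $J$.
\end{proof}

To go from $J$ to $A$ we shall approximate certain almost normal elements of $J$ by elements of finite spectrum. The group $K_1(J)$ need not vanish, and the next lemma removes the obstruction that it could cause. For $y \in J^+$ let $m(y)$ be the least point of the spectrum of $|y| = (y^*y)^{1/2}$.

\begin{lem}\label{gl}
For every $y \in J^+$ we have $\dist(y, \GL_0(J^+)) \leq 2m(y)$.
\end{lem}
\begin{proof}
Both sides are continuous in $y$, and $J^+$ has stable rank one. So we may assume that $y$ is invertible, say $y = u|y|$ with $u$ unitary. Let $\delta > m(y)$, and put $b = (\delta - |y|)_+$ and $E = \overline{bJb}$. Since $J$ is essential, $E$ is a non-zero hereditary subalgebra of $J$. It has stable rank one, and $K_1(E) \to K_1(J)$ is an isomorphism. Hence there is a unitary $v \in 1 + E$ with $[v] = -[u]$ in $K_1(J)$. Then $uv|y| \in \GL_0(J^+)$. As $v - 1$ is supported under the spectral projection of $|y|$ for $[0,\delta)$, we get $\bigl\|uv|y| - y\bigr\| \leq 2\delta$.
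\end{proof}

\begin{pro}\label{qc}
There are projections $p_n \in J$ such that $\|p_nt - tp_n\| \to 0$ and $\|p_na - a\| \to 0$ for all $a \in J$.
\end{pro}
\begin{proof}
By averaging an approximate unit over powers of $\alpha$, we find positive contractions $h_n \in I$ with $\|\alpha(h_n) - h_n\| \to 0$ and $h_na \to a$ for all $a \in J$. Suppose that some non-empty open subinterval of $(0,1)$ misses the spectrum of $h_n$ for infinitely many $n$. Then one continuous function turns these $h_n$ into the required projections. We may therefore assume that every such interval meets the spectrum of $h_n$ for all large $n$.

Put $z_n = th_n \in J$. Let $h$ and $z$ be the classes of $(h_n)$ and $(z_n)$ in $Q = \ell^\infty(A)/c_0(A)$. Then $h$ commutes with $t$ and has spectrum $[0,1]$. Hence $z = th$ is normal and $|z| = h$. For $\omega \in \T$, the dual automorphism $t \mapsto \omega t$ of $A$ induces an automorphism of $Q$ that sends $z$ to $\omega z$. So the spectrum of $z$ is invariant under rotations, and it must be the closed unit disc. The same reasoning applies to every subsequence, and therefore
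\[
m(z_n - \lambda) \to 0 \qquad (|\lambda| \leq 1).
\]
The functions $\lambda \mapsto \dist(z_n - \lambda, \GL_0(J^+))$ are $1$-Lipschitz and vanish for $|\lambda| > 1$. By Lemma~\ref{gl} they tend to zero pointwise, hence uniformly. Theorem~\ref{ks} now gives normal elements $y_n \in J^+$ of finite spectrum with $\|y_n - z_n\| \to 0$.

Let $p_n$ be the spectral projection of $y_n$ for $\{|\lambda| > 1/2\}$. The scalar part of $y_n$ tends to zero, so $p_n \in J$ for large $n$. The class $p \in Q$ of $(p_n)$ commutes with $z$, $z^*$ and $h$, and
\[
hp \geq p/2, \qquad \|h(1-p)\| \leq 1/2 .
\]
Let $r$ be the inverse of $hp$ in $pQp$. Then $tp = thr = zr$ and $t^*p = z^*r$ both lie in $pQp$, so $p$ commutes with $t$. For $a \in J$ we have $ha = a$, whence
\[
\|(1-p)a\| = \|h(1-p)a\| \leq \tfrac12\|(1-p)a\|.
\]
Thus $pa = a$, as required.
\end{proof}

The last step is the usual argument for quasidiagonal extensions, compare \cite[Section 6]{KW}.

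\begin{thm}\label{drone}
Let $W$ be an amenable displacing group, and let $\alpha$ be an automorphism of $W$ with no inner non-zero power. Then
\[
\dr C^*(W \rtimes_\alpha \Z) = \dn C^*(W \rtimes_\alpha \Z) = 1 .
\]
\end{thm}
\begin{proof}
Take $p_n$ as in Proposition~\ref{qc}. For large $n$ the element $p_ntp_n + (1-p_n)t(1-p_n)$ is invertible. Its unitary part $t_n$ commutes with $p_n$, and $t_n \to t$. Put
\[
D_n = p_nJp_n \oplus C^*\bigl((1-p_n)t_n\bigr) \subseteq A .
\]
The first summand is hereditary in $J$ and the second is a quotient of $C(\T)$, so $\dr D_n \leq 1$. The algebra $D_n$ contains $t_n$, and it contains $p_nap_n$ for every $a \in J$. Since $J$ and $t$ generate $A$, we have $\dist(a, D_n) \to 0$ for all $a \in A$. Hence $\dr A \leq 1$. On the other hand, $C(\T)$ is a quotient of $A$, so $\dn A \geq 1$ by~\cite{WZ}.
\end{proof}

\section{Finitely generated examples}\label{secfg}
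We want $W$ to be generated by the $\alpha$-translates of one finitely generated subgroup. Both of our constructions use the following device.

\begin{lem}\label{ladder}
Let $\iota_n, \kappa_n \colon W_n \to W_{n+1}$, $n \geq 1$, be injective group homomorphisms. Suppose that $\kappa_{n+1}\iota_n = \iota_{n+1}\kappa_n$, and that $\iota_n(W_n)$ and $\kappa_n(W_n)$ generate $W_{n+1}$. Then there are a group $W$ and an automorphism $\alpha$ of $W$ with the following properties.
\begin{enumerate}
\item $W$ is the union of subgroups $W_{[a,b]} \cong W_{b-a+1}$, indexed by the integers $a \leq b$. The inclusions of $W_{[a,b]}$ in $W_{[a,b+1]}$ and in $W_{[a-1,b]}$ are $\iota_{b-a+1}$ and $\kappa_{b-a+1}$, respectively.
\item $\alpha(W_{[a,b]}) = W_{[a+1,b+1]}$, and $W \rtimes_\alpha \Z$ is generated by $W_{[0,0]}$ and $t$.
\item If no $\iota_n$ is surjective, then no non-zero power of $\alpha$ is inner.
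\end{enumerate}
\end{lem}
\begin{proof}
The commutation relation says that the maps in (1) define a directed system over the finite intervals of $\Z$. Let $W$ be its limit, and let $\alpha$ be induced by translation of intervals. By induction, $W_{[a,b]}$ is generated by the groups $W_{[i,i]}$ with $a \leq i \leq b$. This gives (2).

Suppose that $\alpha^k = \Ad w$ with $k > 0$. Choose $a,b$ with $w \in W_{[a,b]}$ and $b - a \geq k$. Then $W_{[b+1,b+1]} \subseteq \alpha^k(W_{[a,b]}) = W_{[a,b]}$, so $W_{[a,b+1]} = W_{[a,b]}$. This proves (3).
\end{proof}

One source of such sequences is the following. Let $T$ be a functor on the category of groups and injective homomorphisms. Suppose that there is a natural inclusion $K \subseteq T(K)$, and that $T(K)$ is generated by $K$ and the image of $T(1)$. Put $W_n = T^n(1)$, and let $\iota_n$ be the natural inclusion. Let $\kappa_0$ be the map $1 \to T(1)$, and put $\kappa_n = T(\kappa_{n-1})$. Naturality gives $\kappa_{n+1}\iota_n = \iota_{n+1}\kappa_n$. For $n \geq 1$ the image of $\kappa_n$ contains that of $T(1)$, so Lemma~\ref{ladder} applies.

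For example, fix a group $K$ and take the functor $M \mapsto M \wr K$. The resulting group $R(K)$ is Hall's wreath power of $K$ over $\Z$~\cite{H62}. It is generated by copies $K_i$, $i \in \Z$, of $K$, and $\langle K_{-1}, K_0 \rangle = K_{-1} \wr K_0$. It has an automorphism $\beta$ with $\beta(K_i) = K_{i-1}$. An injection $K \to K'$ induces a $\beta$-equivariant injection $R(K) \to R(K')$, and this is functorial.

We also need an embedding lemma. Its proof follows Hall~\cite{H54} and B.~H.~and H.~Neumann~\cite{NN}.

\begin{lem}\label{perfect}
Every countable amenable group $H$ embeds in a finitely generated perfect amenable group $P$, which is elementary amenable if $H$ is.
\end{lem}
\begin{proof}
Consider the functions $\Z \to H$ that are trivial far to the left and constant far to the right. Let $Q$ be the semidirect product of this group and the shift. Then $Q/\bigoplus_\Z H \cong H \times \Z$. Taking commutators of the shift with functions that are constant on a half-line and trivial elsewhere, we see that $H$ embeds in $[Q,Q]$.

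Enumerate $Q$ as $q_1, q_2, \ldots$. Define $f \colon \Z \to Q$ by $f(2^j) = q_j$, and let $f$ be trivial elsewhere. Let $Q_1 \leq Q^\Z \rtimes \Z$ be generated by $u_1 = f$ and the shift $u_2$. Two different translates of $\{2^j : j \geq 1\}$ share at most one point. Hence the translates of $f$ commute modulo $\bigoplus_\Z Q$, and $Q_1$ is metabelian modulo $Q_1 \cap \bigoplus_\Z Q$. For the same reason, $[Q_1,Q_1]$ contains every $[q_i,q_j]$ in the coordinate $0$. So it contains a copy of $H$.

Let $P \leq Q_1^5 \rtimes A_5$ be generated by $A_5$ and its conjugates by $(u_1,1,1,1,1)$ and $(u_2,1,1,1,1)$. Then $P$ is finitely generated and perfect. It contains $(u_1,u_1^{-1},1,1,1)$ and $(u_2,1,u_2^{-1},1,1)$, and hence their commutator $([u_1,u_2],1,1,1,1)$. Conjugating by words in these two elements shows that $P$ contains $[Q_1,Q_1]$ in the first coordinate. Each of the three steps preserves amenability and elementary amenability.
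\end{proof}

We can now prove our main result.

\begin{thm}\label{main}
Every countable amenable group $H$ embeds in a finitely generated amenable group $G$ such that
\[
\dr C^*(G) = \dn C^*(G) = 1 .
\]
If $H$ is elementary amenable, then $G$ can be chosen elementary amenable.
\end{thm}
\begin{proof}
Apply Lemma~\ref{perfect} to $H \times A_\infty \times \Z$ to obtain $P$, and let $s \in P$ have infinite order. For a group $K$, let $V(K)$ be the group of functions $f \colon P \to R(K)$ that satisfy $f(ps) = \beta^{-1}(f(p))$ and are trivial outside finitely many cosets $p\langle s \rangle$. It is a direct sum of copies of $R(K)$. Let $P$ act on it by left translation, and put
\[
T(K) = V(K) \rtimes P .
\]
Evaluation at $1$ identifies the functions supported on $\langle s \rangle$ with $R(K)$, and conjugation by $s$ acts on them as $\beta$. We include $K$ in $T(K)$ as $K_0 \subseteq R(K)$.

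Then $T$ is a functor of the kind described above, with $T(1) = P$, and $K \neq T(K)$. It preserves countability, amenability and, if $P$ is elementary amenable, elementary amenability. In $T(K)$ we have $sKs^{-1} = K_{-1}$, and the conjugates of $K_{-1}$ by distinct elements of $K = K_0$ commute.

Let $W$ and $\alpha$ be given by Lemma~\ref{ladder}. The group $W$ is a directed union of copies of the groups $T^n(1)$. So it is countable and amenable, and it is elementary amenable if $P$ is. It is generated by copies of $P$, so it is perfect and contains $H$ and $A_\infty$. A finitely generated subgroup lies in some $W_{[a,b]}$, and it is displaced by the element $s$ of $W_{[a,b+1]} = T(W_{[a,b]})$. Thus $W$ is displacing.

By Lemma~\ref{ladder}, no non-zero power of $\alpha$ is inner, and $G = W \rtimes_\alpha \Z$ is generated by $P$ and $t$. Theorem~\ref{drone} finishes the proof.
\end{proof}

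\begin{cor}\label{many}
There are continuum many pairwise non-isomorphic finitely generated elementary amenable groups of exponential growth and infinite Hirsch length whose $C^*$-algebras have decomposition rank one.
\end{cor}
\begin{proof}
Apply Theorem~\ref{main} to $H = H_0 \times (\Z \wr \Z)$, where $H_0$ is finitely generated and solvable. The subgroup $\Z \wr \Z$ forces exponential growth and infinite Hirsch length. There are continuum many choices of $H_0$~\cite{H54}, and a countable group has only countably many finitely generated subgroups.
\end{proof}

\section{An example of Hirsch length one}\label{sechall}
Hall's universal group $U$ is the unique countable locally finite group that contains every finite group and in which any two isomorphic finite subgroups are conjugate. It is simple and contains every countable locally finite group~\cite{H59}.

The group $U$ is displacing. Indeed, for a finite subgroup $K$, embed $K \wr K$ in $U$ and conjugate it so that the acting group becomes $K$. The summand at $1$ is isomorphic to $K$, so it has the form $sKs^{-1}$. It remains to find an automorphism of $U$ for which $U \rtimes \Z$ is finitely generated.

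\begin{lem}\label{gen}
The following holds for all sufficiently large $m$. Let $C \leq B = A_m$ act freely on $\{1, \ldots, m\}$, and embed $B$ in the alternating group $\Alt(B)$ of the set $B$ by left translation. Then there is a permutation $v$ of $B$ that commutes with $C$ and is such that $B$ and $vBv^{-1}$ generate $\Alt(B)$.
\end{lem}
\begin{proof}
We first choose a $7$-element set $S \subseteq \{1, \ldots, m\}$ with $|S \cap cS| \leq 3$ for all $c \in C \setminus \{1\}$. If $S$ fails this for $c$, then the graph on $S$ that joins $y$ to $cy$ has at most five components. Such an $S$ is determined by $c$, a starting point in each component, and the sizes of the components. As $|C| \leq m$, only $O(m^6)$ sets fail, so a suitable $S$ exists.

Let $a$ be a $7$-cycle with support $S$. Put $a_0 = 1$, put $a_i = (1\;\,2\;\,i{+}2)$ for $1 \leq i \leq m-2$, and put $a_{m-1} = a$. These elements generate $B$. The cosets $Ca_i$ are distinct, because non-trivial elements of $C$ move all $m$ points. Let $\Sigma \subseteq B$ be their union, so that $|\Sigma| \leq m^2$.

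We claim that $\Sigma \cap a\Sigma = \{a\}$. Suppose that $ca_i = ac'a_j$ with $c,c' \in C$. Then $c^{-1}c'$ moves at most $21$ points, so $c = c'$ and $a = ca_ia_j^{-1}c^{-1}$. Since $a$ moves seven points, exactly one of $i,j$ equals $m-1$. It follows that $|S \cap cS| \geq 4$, so $c = 1$. The case $j = m-1$ would make $a_i = a^2$ a $7$-cycle, which is impossible. Hence $i = m-1$, and the claim follows.

Define $v(ca_i) = ca_{i+1}$, with indices modulo $m$, and let $v$ fix all other points. Then $v$ commutes with $C$ and has support $\Sigma$. Let $\Gamma = \langle B, vBv^{-1} \rangle$, which lies in $\Alt(B)$ because $B$ is perfect. For $b \in B$, the permutation $v_b = bvb^{-1}$ has support $b\Sigma$. We have $vv_b^{-1} = [v,b] \in \Gamma$, and hence $v_bv_{b'}^{-1} \in \Gamma$ for all $b,b' \in B$.

Since $|B| > 3m^4$, every set of at most $3m^2$ points is disjoint from some $b\Sigma$. Choose $b\Sigma$ and $b'\Sigma$ disjoint from each other and from $\Sigma \cup a\Sigma$. Then $\Gamma$ contains
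\[
[vv_b^{-1}, v_av_{b'}^{-1}] = [v,v_a].
\]
The supports of $v$ and $v_a$ meet only in $a$, so this is a $3$-cycle on $\{a, v(a), v_a(a)\}$.

Consider the equivalence relation on $B$ generated by lying in the support of a common $3$-cycle of $\Gamma$. The group $\Gamma$ contains the alternating group of each class. The relation is invariant under $B$, so the class of $1$ is a subgroup. It is also invariant under $v$, because conjugating a $3$-cycle by $v$ is the same as conjugating it by $vv_b^{-1}$ when $b\Sigma$ misses its support. As $a$ is equivalent to $v(a)$, all of $a_0, \ldots, a_{m-1}$ are equivalent. The class of $1$ is therefore $B$, and $\Gamma = \Alt(B)$.
\end{proof}

\begin{thm}\label{hall}
Hall's universal group $U$ has an automorphism $\alpha$ such that $G = U \rtimes_\alpha \Z$ is finitely generated and $\dr C^*(G) = 1$. The group $G$ is elementary amenable, has Hirsch length one, and has exponential growth.
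\end{thm}
\begin{proof}
Put $W_0 = 1$, put $W_1 = A_m$ with $m$ beyond the threshold in Lemma~\ref{gen}, and put $W_{n+1} = \Alt(W_n)$ for $n \geq 1$. Let $\iota_0 = \kappa_0$ be the trivial map. For $n \geq 1$ let $\iota_n \colon W_n \to W_{n+1}$ be left translation. We define simply transitive actions $\kappa_n \colon W_n \to W_{n+1}$ by induction.

There is an automorphism $\gamma$ of $W_n$ with $\gamma\iota_{n-1} = \kappa_{n-1}$. This is trivial for $n = 1$, and for $n \geq 2$ it holds because two simply transitive actions of a group are conjugate. Take $v$ from Lemma~\ref{gen} for $B = W_n$ and $C = \kappa_{n-1}(W_{n-1})$, and put $\kappa_n = \Ad v \circ \iota_n \circ \gamma$. Then $\kappa_n\iota_{n-1} = \iota_n\kappa_{n-1}$, and the images of $\iota_n$ and $\kappa_n$ generate $W_{n+1}$. Lemma~\ref{ladder} gives a countable locally finite group $W$ and an automorphism $\alpha$ with no inner non-zero power, such that $W \rtimes_\alpha \Z$ is finitely generated.

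The group $W$ contains every finite group. Two isomorphic finite subgroups lie in some $W_{[a,b]} \cong W_n$. They act freely on the set $W_n$, so they are conjugate by a permutation of it. The group $W_n$ acts freely on the set $W_{n+1}$ with an even number of orbits. Repeating the permutation on each orbit gives an even permutation, that is, a conjugating element of $W_{[a,b+2]}$. Hence $W \cong U$, and Theorem~\ref{drone} applies.

Finally, $G$ is (locally finite)-by-$\Z$, so it is elementary amenable of Hirsch length one. It contains an infinite simple group, so it is not virtually nilpotent. By Chou's theorem~\cite{Ch} it has exponential growth.
\end{proof}

\end{document}
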